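\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Stability and splitting of vortex lines]{Stability and splitting of vortex lines\\ in trapped Bose--Einstein condensates at all amplitudes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the linear stability of straight vortex lines of the repulsive Gross--Pitaevskii equation in a harmonic waveguide, for every charge and every chemical potential. The line of charge one is always linearly stable. So is the charge-one vortex in the planar harmonic trap and in every axisymmetric harmonic trap in three dimensions. A line of charge $m\geq2$ is always linearly and nonlinearly unstable: we construct solutions that emerge from it at $t=-\infty$ and split it into $m$ intertwined helices of charge one. The stability windows computed for the planar problem are therefore absent in the waveguide. The instability is deduced from a variational result, namely that a planar vortex of charge $m\geq 2$ is never a local minimizer of the energy at fixed mass and angular momentum. The proofs require neither a restriction on the amplitude nor numerical computation.

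\noindent\textbf{Keywords:} Gross--Pitaevskii equation, multiply charged vortices, Kohn modes, Krein collisions, helical vortices.
\end{abstract}

\maketitle

\section{Introduction}

Vortex lines of charge one are long-lived in atomic Bose--Einstein condensates. Lines of charge two or four, imprinted in elongated condensates, break up into lines of charge one \cite{Shin,Isoshima}. This paper proves such a dichotomy for the Gross--Pitaevskii (GP) equation in a harmonic waveguide, whatever the density of the condensate.

Much of the mathematical work on trapped vortices concerns the planar problem at small amplitude. Kapitula \emph{et al.} \cite{KKC} analyzed the lowest charges in this limit, and Germain, Hani and Thomann \cite{GHT} treated all charges for the resonant approximation. Pelinovsky and Kevrekidis \cite{PK} related the mode of negative Krein signature of the charge-one vortex to a symmetry-breaking bifurcation. Garc\'{\i}a-Azpeitia and Pelinovsky \cite{GP} counted the negative directions of the energy at a small vortex of any charge, and constructed the vortex polygons that bifurcate when rotation removes these directions. Their paper is our starting point.

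At finite amplitude, a negative direction of the energy does not decide dynamical stability. Seiringer \cite{Sei} found such directions for multiply charged vortices in large regions of the parameters, but the dynamics has been studied mainly by computation. Pu \emph{et al.} \cite{Pu} and Koll\'ar and Pego \cite{KP} found that the planar vortex of charge one is spectrally stable throughout the computed range. They also found that the vortex of charge two passes through alternating windows of stability and instability. In three dimensions, simulations show a charge-two line splitting into intertwined filaments \cite{Mot}, and the windows of stability shrink when the trap is elongated \cite{LN}. For related questions without a trap we refer to \cite{dPLMWY,TKK}.

We consider the GP equation
\begin{equation}\label{GP}
iu_t=-\Delta u+r^2u+|u|^2u,
\end{equation}
where $(r,\theta)$ are polar coordinates in the $(x,y)$ plane. It is posed either on $\R^2$ (the \emph{planar trap}) or on $\R^3$ with a free axial variable $z$ (the \emph{waveguide}). The energy, mass and angular momentum are
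\[
E(u)=\int |\nabla u|^2+r^2|u|^2+\tfrac12|u|^4,\qquad N(u)=\int|u|^2,\qquad J(u)=-i\int\bar u\,\partial_\theta u .
\]
In a frame rotating with frequency $\Omega$ the energy becomes $E-\Omega J$. This change of frame has no effect on dynamical stability.

For $m\in\N$ and $\omega>2(m+1)$, the vortex of charge $m$ is the solution
\[
u=e^{-i\omega t}U,\qquad U=\psi(r)e^{im\theta},\qquad \psi>0\ \text{ for } r>0.
\]
In the waveguide it is a straight vortex line. Its amplitude tends to zero as $\omega\downarrow 2(m+1)$, and $\omega\to\infty$ is the Thomas--Fermi limit. Setting $u=e^{-i\omega t}(U+\phi)$ and $\rho=\psi^2$, we obtain the linearized equation
\begin{equation}\label{lin}
i\phi_t=\mathcal H\phi:=(-\Delta+r^2-\omega+2\rho)\phi+U^2\bar\phi .
\end{equation}
We write $\Sigma^n$ for the domain of $H^{n/2}$, where $H$ is the sum of $-\Delta$ and the trapping potential. Thus $\Sigma^1$ is the energy space. Our result is the following.

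\begin{theorem}\label{main}
Let $m\in\N$ and $\omega>2(m+1)$ be arbitrary.
\begin{itemize}
\item[(i)] If $m=1$, all solutions of \eqref{lin}, in the planar trap or in the waveguide, satisfy
\[
\|\phi(t)\|_{\Sigma^1}\le C(1+|t|)\|\phi(0)\|_{\Sigma^1},\qquad t\in\R,
\]
with $C=C(\omega)$. Such a bound also holds for the vortex $\psi(r,z)e^{i\theta}$ in the trap $r^2+\beta^2z^2$ on $\R^3$, for every $\beta>0$ and $\omega>4+\beta$.

\item[(ii)] If $m\ge2$, the planar vortex $U$ is not a local minimizer of $E$ at fixed $N$ and $J$. In particular, there is no $\Omega\in\R$ for which it is a local minimizer of $E-\Omega J$ at fixed $N$.

\item[(iii)] If $m\geq2$, there exist $0<\xi_0<\xi_*$ such that, for every $\xi\in(\xi_0,\xi_*)$, equation \eqref{lin} in the waveguide has a nonzero solution
\begin{equation}\label{mode}
\phi_1=V(r)e^{2im\theta}e^{i(\xi z-\lambda t)}-\overline{W(r)e^{i(\xi z-\lambda t)}},\qquad \sigma:=\operatorname{Im}\lambda>0,
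\end{equation}
of finite energy per unit length.

\item[(iv)] For $m\geq 2$ and each such $\xi$, equation \eqref{GP} has a solution $u$ on a time interval $(-\infty,T]$, which is $2\pi/\xi$-periodic in $z$ and satisfies
\[
\|e^{i\omega t}u(t)-U\|_{\Sigma^3}\le Ce^{\sigma t},
\]
with the norm taken over one period. Given $r_0>0$, for all sufficiently negative $t$ the zero set of $u(t)$ in $\{r\le r_0\}$ consists exactly of $m$ helices
\[
r=a(t),\qquad m\theta+\xi z=\vartheta(t)\pmod{2\pi}.
\]
Each helix has charge one, and $a(t)e^{-\sigma t/m}$ has a positive limit as $t\to-\infty$. In particular, the vortex line is orbitally unstable.
\end{itemize}
\end{theorem}

\begin{remark}
The interval $(\xi_0,\xi_*)$ contains a multiple of $2\pi/\ell$ for all large $\ell$. A multiply charged line is therefore unstable in every sufficiently long periodic waveguide, including at those $\omega$ for which its cross-section is spectrally stable.
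\end{remark}

\begin{remark}
The last assertion of (ii) was proved in \cite{Sei} under additional conditions, for instance $\omega>3m\Omega$ or $m$ large. Item (iii) needs the stronger fact that a single Fourier block of the Hessian has a negative direction for all $\Omega$.
\end{remark}

\begin{remark}
Item (i) is a linear statement, and the factor $1+|t|$ comes only from the phase of the axisymmetric part of $\phi$. We do not prove nonlinear stability of the charge-one vortex at all amplitudes. Items (iii) and (iv) make no claim about traps of finite length.
\end{remark}

For (i) we use the oscillation of the center of mass, known as the Kohn mode \cite{Kohn,FR}. We show that it is the ground state of the one dangerous Fourier block, in the frame rotating with $\Omega=2$. It thus plays the role that the translation mode plays for Ginzburg--Landau vortices in \cite{Mir,GS}.

The main new ingredient for (ii) is a recursion among weighted moments of the profile. Its remainder has a sign, so relations that are exact in the small-amplitude limit persist as inequalities at all amplitudes. For (iii) we tune the axial wavenumber until the block becomes semidefinite, an idea used by Rousset and Tzvetkov \cite{RT} for transverse instability of solitary waves. Here we optimize over the rotation frequency as well, which locates a collision of eigenvalues of opposite Krein signature.

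Section 2 introduces the Fourier blocks of \eqref{lin}. Section 3 treats charge one. In Section 4 we construct negative directions for higher charges, and in Section 5 we convert them into unstable modes. Section 6 constructs the splitting solution and locates its zeros.

\section{Preliminaries}

In Sections 2 and 3 we treat the planar trap and the trap $r^2+\beta^2z^2$, $\beta>0$, together. We call these the \emph{confined cases}, since $H$ has compact resolvent in both. In the planar case one sets $\beta=0$ and omits $z$.

Let $H_j$ be the restriction of $H$ to functions proportional to $e^{ij\theta}$. Functions of $r$ are integrated against $2r\,dr$, and functions of $(r,z)$ against $2r\,dr\,dz$. We recall that $\Sigma^n$ is an algebra for $n\ge2$, and that $\Sigma^3$ embeds in the space of $C^1$ functions that are bounded together with their gradients.

\subsection{Primary branches of radially symmetric vortices}

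The lowest eigenvalue of $H_m$ is $\omega_m=2(m+1)+\beta$, with eigenfunction $r^me^{-(r^2+\beta z^2)/2}$. The next lemma is standard; compare \cite{Sei}.

\begin{lemma}\label{profile}
In the confined cases, for each $\omega>\omega_m$ the equation
\begin{equation}\label{stat}
A\psi=0,\qquad A:=H_m-\omega+\psi^2,
\end{equation}
has a unique positive solution of finite energy. Moreover, $A\ge0$ and $U=\psi e^{im\theta}$ is a Schwartz function. The map $\omega\mapsto U$ is continuous into $\Sigma^1$, and $\psi/\|\psi\|_{L^2}$ tends to the ground state of $H_m$ in the energy norm as $\omega\downarrow\omega_m$. In the planar case, $\psi=r^m\sqrt{g(r^2)}$ with $g$ smooth and positive on $[0,\infty)$.
\end{lemma}

\begin{proof}
The functional $I(f)=\av{(H_m-\omega)f,f}+\frac12\int f^4$ is coercive and has a negative minimum. The modulus of a minimizer is a positive solution. For any positive solution, $\psi$ is the ground state of $A$, so $A\geq0$. Uniqueness then follows from
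\[
I(f)-I(\psi)=\av{Af,f}+\tfrac12\int(f^2-\psi^2)^2 .
\]
Bootstrapping in the spaces $\Sigma^n$ shows that $U$ is Schwartz, with bounds locally uniform in $\omega$. Compactness and uniqueness of the positive minimizer give continuity. The limit at $\omega_m$ follows from
\[
\av{(H_m-\omega_m)\psi,\psi}\le(\omega-\omega_m)\|\psi\|^2_{L^2}
\]
and the spectral gap of $H_m$. Finally, $\psi/r^m$ is a smooth nonnegative radial solution of an elliptic equation in dimension $2m+2$. It is positive at the origin by the strong maximum principle.
\end{proof}

\subsection{Blocks of the linearized operator}

Expand
\[
\phi=e^{im\theta}\Big[a+ib+\sum_{k\geq1}\big(V_ke^{ik\theta}-\overline{W_k}e^{-ik\theta}\big)\Big],
\]
where the coefficients do not depend on $\theta$ and $a,b$ are real. Equation \eqref{lin} splits into
\begin{equation}\label{zero}
a_t=Ab,\qquad b_t=-(A+2\rho)a
\end{equation}
and, for $\w=(V_k,W_k)$ and $k\geq 1$,
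\begin{equation}\label{block}
i\w_t=RK_k\w,
\end{equation}
where
\[
K_k=\begin{bmatrix}H_{m+k}-\omega+2\rho&-\rho\\-\rho&H_{m-k}-\omega+2\rho\end{bmatrix},\qquad
R=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.
\]
The flow \eqref{block} preserves the Hermitian form of $K_k-\lambda R$ for every $\lambda\in\R$. For $\lambda=k\Omega$ this operator is the block of the Hessian in the rotating frame studied in \cite{GP}. In the waveguide, $K_k$ and $A$ are the planar operators plus $-\partial_z^2$.

\begin{lemma}\label{PF}
In the confined cases, the lowest eigenvalue $\Lambda_k(\lambda)$ of $K_k-\lambda R$ is simple for all $k\geq1$ and $\lambda\in\R$. It has a unit eigenvector $\mathbf e$ whose two components are positive for $r>0$. The function $\Lambda_k$ is real analytic, and $\Lambda_k'(\lambda)=-\av{R\mathbf e,\mathbf e}$.
\end{lemma}

\begin{proof}
Replacing $(V,W)$ by $(|V|,|W|)$ does not increase the quadratic form. If $(V,W)$ is a real ground state, then so is $(|V|,|W|)$. Neither component vanishes identically, because $\rho>0$ for $r>0$. Both are then positive for $r>0$ by the strong maximum principle, and equality of the two forms forces $VW>0$. Hence two real ground states cannot be orthogonal. The remaining claims follow from analytic perturbation theory \cite[Ch.~VII]{Kato}.
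\end{proof}

The blocks $k=0$ and $k\ge 2m$ are known not to produce instability \cite{KP}. We need a quantitative version.

\begin{lemma}\label{easy}
In the confined cases, and in the waveguide with or without periodicity in $z$, the flows \eqref{block} with $k\geq2m$ are bounded in the energy norm, uniformly in $k$ and $t$. The flow \eqref{zero} has norm at most $C(1+|t|)$.
\end{lemma}

\begin{proof}
For $k\ge 2m$ we have
\begin{align*}
\av{K_k\w,\w}={}&\av{AV,V}+\av{AW,W}\\
&+\int\frac{k^2+2mk}{r^2}|V|^2+\frac{k^2-2mk}{r^2}|W|^2+\rho|V-W|^2 .
\end{align*}
This expression is nondecreasing in $k$, and for $k=2m$ it is positive unless $\w=0$. In the confined cases, compactness gives $K_k\geq c>0$ for all $k\geq 2m$. Adding $-\partial_z^2$ preserves this bound. Since $K_k-\operatorname{diag}(H_{m+k},H_{m-k})$ is bounded uniformly in $k$, the conserved form of $K_k$ is uniformly equivalent to the squared energy norm.

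In the same way, $A+2\rho$ is coercive. Conservation of $\av{(A+2\rho)a,a}+\av{Ab,b}$ therefore controls $\|a\|_{\Sigma^1}$ and $\av{Ab,b}$. By \eqref{zero}, it also controls $b_t$ in the dual space $\Sigma^{-1}$. Interpolation gives $\|b\|^2_{\Sigma^1}\le C(\av{Ab,b}+\|b\|^2_{\Sigma^{-1}})$, which finishes the proof.
\end{proof}

\section{Stability of the charge-one vortex}

For $m=1$, Lemma \ref{easy} leaves only the block $k=1$.

\begin{proposition}\label{kohn}
Let $m=1$ and $\omega>\omega_1$. In the confined cases, $\Lambda_1(2)=0$ and $\Lambda_1'(2)<0$. Hence $K_1-\lambda R$ is strictly positive for $\lambda$ slightly below $2$.
\end{proposition}

\begin{proof}
The operators $B_\pm=(x\pm iy)\mp(\partial_x\pm i\partial_y)$ satisfy $[H,B_\pm]=\pm2B_\pm$. We have $B_+U=Ve^{2i\theta}$ and $B_-U=W$, where
\[
V=r\psi+\frac{\psi}{r}-\psi_r,\qquad W=r\psi+\frac{\psi}{r}+\psi_r .
\]
Apply $B_\pm$ to $(H-\omega+\rho)U=0$ and use $\rho_r\psi=\rho(W-V)$. The result is
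\[
(H_2-\omega-2+2\rho)V=\rho W,\qquad (H_0-\omega+2+2\rho)W=\rho V .
\]
Thus $(V,W)$ lies in the kernel of $K_1-2R$. An integration by parts gives
\begin{equation}\label{kohnsign}
\|V\|_{L^2}^2-\|W\|_{L^2}^2=4\|\psi\|_{L^2}^2>0 .
\end{equation}

Let $\mathbf k_\omega$ be the vector $(V,W)$ normalized in $L^2$, and let $\mathbf e_\omega$ be the positive unit ground state of $K_1-2R$. Both are eigenvectors and the ground state is simple, so
\[
\av{\mathbf k_\omega,\mathbf e_\omega}\in\{-1,0,1\}.
\]
By Lemma \ref{profile}, $\mathbf k_\omega$ depends continuously on $\omega$ in $L^2$.

The terms of $K_1$ containing $\rho$ form a nonnegative matrix, and $\Lambda_1(2)\le0$. Hence $\mathbf e_\omega$ is bounded in the energy norm, and so relatively compact in $L^2$, when $\omega$ stays bounded. Any limit point as $\omega\to\omega'>\omega_1$ is a nonnegative unit eigenvector of the limiting operator, so it equals $\mathbf e_{\omega'}$. The overlap $\av{\mathbf k_\omega,\mathbf e_\omega}$ is thus continuous, and therefore constant, on $(\omega_1,\infty)$.

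As $\omega\downarrow\omega_1$, the vector $\mathbf k_\omega$ tends to a positive multiple of $(r^2,1)e^{-(r^2+\beta z^2)/2}$. Along a subsequence, $\mathbf e_\omega$ tends to a nonnegative unit vector. The constant overlap is therefore positive, and $\mathbf k_\omega=\mathbf e_\omega$ for every $\omega$. This proves $\Lambda_1(2)=0$. The sign of $\Lambda_1'(2)$ follows from \eqref{kohnsign} and Lemma \ref{PF}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
For $\lambda$ slightly below $2$, the conserved form of $K_1-\lambda R$ is equivalent to the squared energy norm. This remains true in the waveguide, where $-\partial_z^2$ is added. The flow in the block $k=1$ is thus bounded, and Lemma \ref{easy} covers the other blocks.
\end{proof}

\section{Negative directions for multiply charged vortices}

From now on $m\geq2$, the operators $K_k$ are the planar ones, and we work in the block $k=m$. Put
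\[
Q_\lambda(\w)=\av{(K_m-\lambda R)\w,\w},\qquad S(\w)=\av{R\w,\w},\qquad \epsilon=\omega-2(m+1).
\]
The sign of $S$ is the Krein signature. The number $\epsilon>0$ is not assumed to be small. This section proves the following.

\begin{proposition}\label{key}
For every $m\geq2$ and $\epsilon>0$ there exist $\lambda_0\in\R$ and vectors $\w_\pm$ of finite energy such that
\[
Q_{\lambda_0}(\w_+)<0,\qquad Q_{\lambda_0}(\w_-)<0,\qquad S(\w_-)<0<S(\w_+).
\]
\end{proposition}

\subsection{Moment identities}

We use the variable $s=r^2$, and primes denote $d/ds$. Recall that $\rho=s^mg(s)$, and define
\[
\eta=-\frac{g'}{g},\qquad \delta=\eta-1,\qquad \gamma=\frac{r\psi_r}{\psi}=m-s\eta .
\]
The function $\delta$ measures the deviation of the profile from the Hermite--Gauss function $r^me^{-r^2/2}$. Equation \eqref{stat} reads $2\gamma'+\gamma^2/s=m^2/s+s+\rho-\omega$, that is,
\begin{equation}\label{ric}
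2s\delta'=\epsilon-\rho-2(m+1)\delta+s\delta(\delta+2).
\end{equation}
In particular, $\delta(0)=\epsilon/(2m+2)\neq0$. For integers $j\geq0$ we set
\[
\av{f}_j=\frac{\int_0^\infty f\,s^jg\,ds}{\int_0^\infty s^jg\,ds}
\]
and
\[
\eta_j=\av{\eta}_j,\qquad \rho_j=\av{\rho}_j>0,\qquad Z_j=\av{s\delta^2}_j>0,\qquad D_j=2(m-j)(\eta_j-1).
\]
The functions $\sqrt g$ and $\eta\sqrt g=-2(\sqrt g)'$ decay rapidly, which justifies all integrations by parts below. The simplest of them give
\begin{equation}\label{parts}
\av{s\eta}_j=j+1,\qquad \av{s\eta\rho}_j=\frac{j+m+1}{2}\rho_j,\qquad \av{s}_j=\frac{j+1}{\eta_{j+1}} .
\end{equation}
In particular, $\eta_j>0$ for $j\ge1$.

\begin{lemma}\label{moments}
For $j\geq0$ and $n\geq1$,
\begin{align}
\epsilon&=\rho_j+D_j+Z_j,\label{A}\\
(j+1)\epsilon&=\frac{j+m+1}{2}\rho_j+(2m-j)Z_j+2(m-j-1)\av{s\delta}_j,\label{B}\\
\epsilon-\frac{D_n}{\eta_n}&=\frac{n+m}{2n}(\epsilon-D_{n-1})+\frac{3(m-n)+2}{2n}Z_{n-1}.\label{C}
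\end{align}
Consequently $0\le D_j<\epsilon$ for all $j$, and
\begin{align}
D_{n-1}&\geq\frac{m-n}{m+n}\,\epsilon, && 1\le n\le m,\label{down}\\
\frac{D_n}{\eta_n}&\geq c_n\epsilon+(1-c_n)D_{n-1},\quad c_n:=\frac{n-m}{2n}, && n>m.\label{up}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{ric},
\begin{align*}
(2s^{j+1}g\delta)'&=s^jg\,[\epsilon-\rho+2(j-m)\delta-s\delta^2],\\
\big(s^{j+2}g\,\delta(\delta+2)\big)'&=s^{j+1}g\,[\eta(\epsilon-\rho)+(j-2m)\delta^2+2(j+1-m)\delta].
\end{align*}
Integrating and using \eqref{parts}, we get \eqref{A} and \eqref{B}. By \eqref{parts}, the last term of \eqref{B} equals $(j+1)D_{j+1}/\eta_{j+1}$. Eliminating $\rho_j$ and setting $n=j+1$ gives \eqref{C}.

The coefficient of $Z_{n-1}$ in \eqref{C} is negative for $n>m$, which gives \eqref{up}. It is positive for $n\le m$, which gives
\[
D_{n-1}\geq\frac{m-n}{m+n}\,\epsilon+\frac{2n}{m+n}\,\frac{D_n}{\eta_n}.
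\]
Starting from $D_m=0$, induction in both directions shows that all $D_j$ are nonnegative, and \eqref{down} follows. The bound $D_j<\epsilon$ comes from \eqref{A}.
\end{proof}

\subsection{Core and surface vectors}

We use test vectors $\w=\psi\,(p,q)$ with real $p,q$. Let
\[
\mathcal Mf=-4sf''-4(1+\gamma)f'.
\]
Then $(K_m-\lambda R)\w=\psi\,(f_+,f_-)$, where
\begin{equation}\label{fpm}
\begin{aligned}
f_+&=\mathcal Mp+\Big(\frac{3m^2}{s}-\lambda\Big)p+\rho(p-q),\\
f_-&=\mathcal Mq+\Big(\lambda-\frac{m^2}{s}\Big)q-\rho(p-q).
\end{aligned}
\end{equation}
In all our choices, $\psi p$ and $\psi q$ are smooth, rapidly decaying functions of $s\in[0,\infty)$, and $\psi p$ vanishes at $s=0$. Such vectors have finite energy, and
\[
Q_\lambda(\w)=\int_0^\infty\rho\,(pf_++qf_-)\,ds .
\]
We note that
\begin{equation}\label{powers}
\mathcal Ms^{m/2}=\Big(2m\eta-\frac{3m^2}{s}\Big)s^{m/2},\qquad
\mathcal Ms^{-m/2}=\Big(\frac{m^2}{s}-2m\eta\Big)s^{-m/2}.
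\end{equation}

\begin{lemma}\label{tests}
Let $\lambda>0$.
\begin{itemize}
\item[(a)] If $\lambda\le 2m+2D_0-\epsilon$, there is $\w_-$ with $Q_\lambda(\w_-)<0$ and $S(\w_-)<0$.
\item[(b)] If $2m\eta_{2m}(\lambda+\epsilon-D_{2m})\le\lambda^2$, there is $\w_+$ with $Q_\lambda(\w_+)<0$ and $S(\w_+)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take $(p,q)=(0,s^{-m/2})$, which fills the vortex core. Clearly $S<0$. By \eqref{powers} and \eqref{A}, $Q_\lambda$ is a positive multiple of
\[
\lambda-2m\eta_0+\rho_0=\lambda-(2m+2D_0-\epsilon)-Z_0<0 .
\]

(b) Take $(p,q)=s^{m/2}(1,c)$ with $c=\rho_{2m}/(\lambda+\rho_{2m})\in(0,1)$, so that $S>0$. By \eqref{parts}, $\eta_{2m}=2m\av{1/s}_{2m}$. Hence $Q_\lambda$ is a positive multiple of
\[
2m\eta_{2m}-\lambda+c^2\lambda+(1-c)^2\rho_{2m}=2m\eta_{2m}-\frac{\lambda^2}{\lambda+\rho_{2m}} .
\]
This is negative because $\rho_{2m}<\epsilon-D_{2m}$ by \eqref{A}.
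\end{proof}

\subsection{Charges $m\geq3$}

We verify both conditions of Lemma \ref{tests} at
\[
\lambda_0=2m+\frac{\epsilon}{5}=2m(1+h),\qquad h:=\frac{\epsilon}{10m}.
\]

\subsubsection*{Condition (a)}
For $m\geq4$, \eqref{down} with $n=1$ gives
\[
2D_0-\epsilon\geq\frac{m-3}{m+1}\,\epsilon\geq\frac\epsilon5 .
\]
For $m=3$, \eqref{C} with $n=1$ gives $2D_0-\epsilon=D_1/\eta_1+4Z_0$, where $D_1=4(\eta_1-1)$. By the Cauchy--Schwarz inequality and \eqref{parts},
\[
Z_0\geq\frac{\av{s\delta}_0^2}{\av{s}_0}=\frac{(\eta_1-1)^2}{\eta_1}.
\]
Hence $2D_0-\epsilon\geq D_1$, and $D_1\geq\epsilon/5$ by \eqref{down} with $n=2$.

\subsubsection*{Condition (b)}
For $n>m$ put $a_n=D_n/(\epsilon\eta_n)$ and $b_n=D_n/\epsilon$, and let $b_m=0$. By \eqref{up} and the definition of $D_n$,
\[
a_n\geq c_n+(1-c_n)b_{n-1},\qquad \frac1{b_n}=\frac1{a_n}+\frac{5mh}{n-m}.
\]
The first right-hand side increases with $c_n$, since $b_{n-1}<1$. For $m\geq3$ we have
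\[
c_{2m-2}\geq\frac18,\quad c_{2m-1}\geq\frac15,\quad c_{2m}=\frac14,\qquad \frac{5m}{m-2}\le15,\quad \frac{5m}{m-1}\le\frac{15}2 .
\]
We obtain successively
\[
b_{2m-2}\geq\frac1{8(1+2h)},\qquad
\frac1{a_{2m-1}}\le\frac{10(1+2h)}{3+4h}\le\frac{10}3+\frac{20}9h,\qquad
b_{2m-1}\geq\frac{3}{10(1+3h)},
\]
and therefore
\begin{equation}\label{alow}
a_{2m}\geq\frac14+\frac9{40(1+3h)} .
\end{equation}
Since $1/\eta_{2m}=1+5ha_{2m}$, condition (b) is equivalent to $F(a_{2m})\geq1$, where
\[
F(a)=\frac{1+h}5+a(1+h)^2+\frac{a}{1+5ha}.
\]
The function $F$ is increasing. For $0<a\le2/5$ we have $1/(1+5ha)\geq1-2h$, so
\[
F(a)\geq\frac{1+h}5+a(2+h^2).
\]
In particular $F(2/5)>1$, which settles the case $a_{2m}\geq2/5$. If $a_{2m}<2/5$, then \eqref{alow} gives
\[
F(a_{2m})-1\geq\frac h5+\frac{h^2}4+\frac9{20(1+3h)}-\frac3{10}
=\frac{15h^3+17h^2-14h+3}{20(1+3h)} .
\]
This is positive, because $17h^2-14h+3$ has negative discriminant. Proposition \ref{key} follows for $m\geq3$.

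\subsection{Charge $m=2$}

Here the core and surface vectors have to be coupled. We write $\av{\cdot}$ for $\av{\cdot}_0$, and divide $Q_\lambda$ and $S$ by $\int_0^\infty g\,ds$. Let
\[
M_n=\av{s^n},\qquad P_n=\av{s^n\rho},\qquad Y_n=\av{s^{n+1}\delta^2},\qquad d=\av{s\delta}=1-M_1 .
\]
From \eqref{parts},
\begin{equation}\label{parts2}
\begin{gathered}
\av{s^{n+1}\delta}=(n+1)M_n-M_{n+1},\\
\av{s^n\gamma}=(1-n)M_n,\qquad \av{s^n\gamma\rho}=\tfrac12(1-n)P_n .
\end{gathered}
\end{equation}
Identities \eqref{A} and \eqref{B} for $j=0,1,2$ are equivalent to
\begin{equation}\label{six}
\begin{aligned}
4\av{\delta}&=\epsilon-P_0-Y_0, &\qquad \epsilon&=\tfrac32P_0+4Y_0+2d,\\
Y_1&=4d, & \epsilon M_1-P_1&=6d,\\
Y_2&=\epsilon M_2-P_2, & \av{s^3\delta}&=\tfrac14P_2-\tfrac12\epsilon M_2 .
\end{aligned}
\end{equation}
In particular $d>0$ and $P_0<2\epsilon/3$. Differentiating \eqref{ric}, and using \eqref{ric} once more, we find
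\begin{equation}\label{Meta}
\mathcal M\eta=\frac2s\,(\epsilon-\rho-6\delta+\gamma\rho).
\end{equation}

\subsubsection{Case $\epsilon\geq9$}
Let $\lambda_0=3+\epsilon/3\geq6$. For $\w_-$ we take $(p,q)=(\eta,\,4/s-\eta)$. This is the test vector of \cite[Theorem 2]{Sei}; see also \cite{Mir}. We have $p-q=-2\gamma/s$. At $\lambda=0$, formulas \eqref{fpm}, \eqref{powers} and \eqref{Meta} give $f_\pm=\pm2(\omega-\rho)/s$. By \eqref{parts2},
\[
S(\w_-)=-8,\qquad Q_{\lambda_0}(\w_-)=8\lambda_0-4\omega+2P_0=2P_0-\tfrac43\epsilon<0 .
\]

For $\w_+$ we use Lemma \ref{tests}(b). By \eqref{up}, $D_4/\eta_4\geq\epsilon/4$, where $D_4=4(1-\eta_4)$. Thus $\eta_4\le16/(16+\epsilon)$ and $D_4>1$. Since $\epsilon=3\lambda_0-9$,
\[
4\eta_4(\lambda_0+\epsilon-D_4)\le\frac{64(4\lambda_0-10)}{3\lambda_0+7}<\lambda_0^2 .
\]
The last inequality holds because $3\lambda^3+7\lambda^2-256\lambda+640$ equals $4$ at $\lambda=6$ and increases for $\lambda\geq6$.

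\subsubsection{Case $0<\epsilon\le9$}
Let $\lambda_0=4$. For $\tau\in\R$, consider the vector $\w^\tau$ given by
\[
p=2s+(s+2)\delta,\qquad q=\frac{8+\tau}{s}-(s+2)\delta .
\]
From \eqref{ric} and \eqref{Meta},
\[
\mathcal M\big((s+2)\delta\big)=\Big(\frac4s-2\Big)(\epsilon-\rho)-\Big(\frac{24}s+4s\Big)\delta+\frac{2(s+2)}{s}\gamma\rho .
\]
For $\tau=0$ we have $p-q=-2(s+2)\gamma/s$, and \eqref{fpm} at $\lambda=4$ reduces to
\[
f_+=-f_-=f:=\Big(\frac4s-2\Big)(\epsilon-\rho)+4\delta .
\]
Using the symmetry of the form for the cross term, we get
\[
Q_4(\w^\tau)=-2\av{s(s+2)\gamma f}-2\tau\av{sf}+\tau^2\av{\rho-4\delta}.
\]
We evaluate these averages by \eqref{parts2}, \eqref{six} and $\gamma=2-s-s\delta$. First,
\begin{align*}
\av{(8-2s^2)(\epsilon-\rho)\gamma}&=8\epsilon-4P_0+2\epsilon M_2-P_2,\\
\av{s(s+2)\delta\gamma}&=4d-\av{s^3\delta}-Y_2-2Y_1=-4d+\tfrac34P_2-\tfrac12\epsilon M_2 .
\end{align*}
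The first line plus four times the second gives
\[
\av{s(s+2)\gamma f}=8\epsilon-4P_0-16d+2P_2=8P_0+32Y_0+2P_2 .
\]
Next,
\[
\av{sf}=4(\epsilon-P_0)-8d=2P_0+16Y_0,\qquad \av{\rho-4\delta}=\tfrac12P_0-3Y_0-2d .
\]
Altogether,
\begin{equation}\label{Qtau}
Q_4(\w^\tau)=-\big(16+4\tau-\tfrac12\tau^2\big)P_0-(64+32\tau+3\tau^2)Y_0-2\tau^2d-4P_2 .
\end{equation}
All four terms are negative for $\tau=-5/2$ and for $\tau=10$.

It remains to find the two signatures. By \eqref{parts2},
\begin{align*}
S(\w^\tau)&=-4\av{(s+2)(s^2+4)\gamma}-2\tau\av{8-s(s+2)\delta}-\tau^2\\
&=8M_3+(8-2\tau)M_2-32-12\tau-\tau^2 .
\end{align*}
The second line of \eqref{six} says that $M_2=4-\av{s^2\eta^2}$ and $\omega M_1=6+P_1$. The third line gives $8M_3=4\omega M_2-2P_2$ and $P_2<\epsilon M_2$. Since $M_2\ge M_1^2$, we deduce
\[
\frac{36}{\omega^2}\le M_2\le4,\qquad (2\omega+12)M_2\le 8M_3\le4\omega M_2 .
\]
As $\omega=6+\epsilon\le15$, it follows that
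\[
S(\w^{-5/2})\geq\frac{36(2\omega+25)}{\omega^2}-\frac{33}4\geq\frac{44}5-\frac{33}4>0,\qquad
S(\w^{10})\le48M_2-252<0 .
\]
We take $\w_+=\w^{-5/2}$ and $\w_-=\w^{10}$. The proof of Proposition \ref{key} is complete. \qed

\section{Unstable modes of the vortex line}

\subsection{A negative direction with zero Krein quantity}

Write $\Lambda=\Lambda_m$ for the lowest eigenvalue of $K_m-\lambda R$.

\begin{lemma}\label{top}
The function $\Lambda$ attains its maximum over $\R$ at a point $\lambda_*$, and
\[
\Lambda(\lambda_*)=-\xi_*^2\ \text{ for some }\xi_*>0,\qquad \Lambda''(\lambda_*)<0 .
\]
The positive unit eigenvector $\w_*=(V_*,W_*)$ at $\lambda_*$ satisfies $S(\w_*)=0$ and $W_*(0)>0$.
\end{lemma}

\begin{proof}
We have $Q_\lambda=Q_{\lambda_0}-(\lambda-\lambda_0)S$. Test with the vectors of Proposition \ref{key}, using $\w_+$ for $\lambda\geq\lambda_0$ and $\w_-$ for $\lambda\le\lambda_0$. This gives
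\[
\Lambda(\lambda)\le-c\,(1+|\lambda-\lambda_0|),\qquad c>0 .
\]
So the maximum is attained and is negative. By Lemma \ref{PF}, $S(\w_*)=-\Lambda'(\lambda_*)=0$.

Thus $R\w_*$ is a unit vector orthogonal to $\w_*$. On the orthogonal complement of $\w_*$, the operator $K_m-\lambda_*R+\xi_*^2$ is strictly positive. Second-order perturbation theory gives
\[
\Lambda''(\lambda_*)=-2\av{(K_m-\lambda_*R+\xi_*^2)^{-1}R\w_*,R\w_*}<0 .
\]
Finally, $W_*$ is a radial function on $\R^2$ satisfying $(H-\omega+2\rho+\lambda_*+\xi_*^2)W_*=\rho V_*\geq0$. The strong maximum principle gives $W_*(0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
For small $\tau$, let
\[
u_\tau=c_\tau U+\tau(V_*e^{2im\theta}-W_*),
\]
where $c_\tau=1+\mathcal O(\tau^2)$ is chosen so that $N(u_\tau)=N(U)$. The three terms have angular indices $m$, $2m$ and $0$, and $\|V_*\|_{L^2}=\|W_*\|_{L^2}$. Hence $J(u_\tau)=mN(u_\tau)=J(U)$. Since $U$ is a critical point of $E-\omega N$,
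\[
E(u_\tau)-E(U)=\pi\tau^2\av{K_m\w_*,\w_*}+\mathcal O(|\tau|^3)=-\pi\xi_*^2\tau^2+\mathcal O(|\tau|^3).
\]
This is negative for small $\tau\ne0$.
\end{proof}

\subsection{Collision of eigenvalues}

By \eqref{block}, the function \eqref{mode} solves \eqref{lin} if $\w=(V,W)$ satisfies
\begin{equation}\label{pencil}
(K_m+\xi^2)\w=\lambda R\w .
\end{equation}

\begin{proposition}\label{collision}
There is $\xi_0\in(0,\xi_*)$ such that, for every $\xi\in(\xi_0,\xi_*)$, problem \eqref{pencil} has a solution with $\sigma=\operatorname{Im}\lambda>0$ and $W(0)\neq0$. Moreover, the flow of $i\w_t=R(K_m+\xi^2)\w$ has norm at most $Ce^{\sigma|t|}$ in the energy space.
\end{proposition}

\begin{proof}
Since $R$ is bounded, the simple eigenvalue $\Lambda(\lambda)$ extends holomorphically to complex $\lambda$ near $\lambda_*$. So does an eigenvector, as a map into the domain of $K_m$ \cite[Ch.~VII]{Kato}. By Lemma \ref{top} we can write
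\[
\Lambda(\lambda)=-\xi_*^2-\kappa(\lambda)^2,
\]
where $\kappa$ is holomorphic, $\kappa(\lambda_*)=0$ and $\kappa'(\lambda_*)>0$. For $\xi$ slightly below $\xi_*$, the equation $\Lambda(\lambda)=-\xi^2$ has the root
\[
\lambda=\kappa^{-1}\Big(i\sqrt{\xi_*^2-\xi^2}\Big)=\lambda_*+\frac{i\sqrt{\xi_*^2-\xi^2}}{\kappa'(\lambda_*)}+\mathcal O(\xi_*-\xi).
\]
Its imaginary part is positive, and the corresponding eigenvector solves \eqref{pencil}. As $\xi\uparrow\xi_*$, the component $W$ tends to $W_*$ in $H^2(\R^2)$, so $W(0)\ne0$.

For $\xi$ close enough to $\xi_*$, the second eigenvalue of $K_m+\xi^2-\lambda_*R$ is positive. Let $\mathcal B$ be the Hermitian form of this operator. It is conserved by the flow. By the min-max principle, there is no two-dimensional subspace on which $\mathcal B$ is nonpositive.

The vectors $\w$ and $\bar\w$ solve \eqref{pencil} with $\lambda$ and $\bar\lambda$, and they span an invariant plane $\Pi$. The flow multiplies them by scalars of modulus $e^{\pm\sigma t}$, so
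\[
\mathcal B(\w,\w)=\mathcal B(\bar\w,\bar\w)=0 .
\]
Since $\mathcal B$ cannot vanish on $\Pi$, it has signature $(1,1)$ there. The $\mathcal B$-orthogonal complement of $\Pi$ is closed, invariant and complementary to $\Pi$. On it $\mathcal B$ is positive definite, because $\Pi$ already contains a negative vector. It is also coercive there, since $\mathcal B$ differs from the squared energy norm by a compact form. The flow is therefore bounded on the complement, and bounded by $Ce^{\sigma|t|}$ on $\Pi$.
\end{proof}

\begin{remark}
Proposition \ref{collision} contains item (iii) of Theorem \ref{main}.
\end{remark}

\section{Individual vortices in the splitting solution}

Fix $\xi\in(\xi_0,\xi_*)$. Let $X^n$ be the closed subspace of $\Sigma^n\big(\R^2\times(\R/\tfrac{2\pi}{\xi}\mathbb Z)\big)$ formed by the functions
\begin{equation}\label{helical}
e^{im\theta}\,\Phi(r,m\theta+\xi z),
\end{equation}
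with $\Phi$ of period $2\pi$ in its second argument. This class contains $U$ and the mode $\phi_1$ of \eqref{mode}. It is preserved by the linearized flow and by the cubic nonlinearity.

\subsection{Construction of the solution}

The operator $-i\mathcal H$ is a bounded perturbation of $-iH$ on $X^1$ and on $X^3$. It therefore generates a strongly continuous real-linear group $G(t)$ on both spaces.

\begin{lemma}\label{group}
For $t\geq0$ we have $\|G(t)\|_{X^3\to X^3}\le Ce^{\sigma t}$.
\end{lemma}

\begin{proof}
Functions of the form \eqref{helical} involve only the block \eqref{zero} and the blocks $K_{nm}+n^2\xi^2$, $n\geq1$. Lemma \ref{easy} applies to \eqref{zero} and to $n\geq2$, and Proposition \ref{collision} applies to $n=1$. This proves the bound on $X^1$. The space $X^3$ is the domain of the generator in $X^1$, and its norm is equivalent to the graph norm. The bound transfers to $X^3$ because $G(t)$ commutes with its generator.
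\end{proof}

\begin{proposition}\label{ancient}
There are $T\in\R$ and a solution $u=e^{-i\omega t}(U+\phi_1+\chi)$ of \eqref{GP} in $C((-\infty,T];X^3)$ such that $\|\chi(t)\|_{X^3}\le Ce^{2\sigma t}$.
\end{proposition}

\begin{proof}
The perturbation $\phi=\phi_1+\chi$ must satisfy
\[
i\phi_t=\mathcal H\phi+\mathcal N(\phi),\qquad \mathcal N(\phi)=2U|\phi|^2+\bar U\phi^2+|\phi|^2\phi .
\]
On the unit ball of $X^3$,
\[
\|\mathcal N(\phi)-\mathcal N(\tilde\phi)\|\le C(\|\phi\|+\|\tilde\phi\|)\|\phi-\tilde\phi\|.
\]
By elliptic regularity for \eqref{pencil}, $\phi_1(t)\in X^3$, with norm $\mathcal O(e^{\sigma t})$. We solve
\[
\chi(t)=-\int_{-\infty}^tG(t-t')\big[i\mathcal N(\phi_1+\chi)(t')\big]\,dt'
\]
in the space of continuous functions with norm $\sup_{t\le T}e^{-2\sigma t}\|\chi(t)\|_{X^3}$.

Consider the ball of radius $C_1$, with $T$ so negative that $C_1e^{\sigma T}\le1$ and $\phi_1+\chi$ stays in the unit ball of $X^3$. By Lemma \ref{group}, the right-hand side has norm at most $C_2$ and Lipschitz constant at most $C_2e^{\sigma T}$, with $C_2$ independent of $C_1$ and $T$. Take $C_1=C_2$ and then $T$ sufficiently negative. The contraction principle gives $\chi$.
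\end{proof}

\subsection{Helices of charge one}

\begin{proof}[Proof of Theorem \ref{main}(iv)]
Let $u$ be the solution of Proposition \ref{ancient}. Put $\zeta=x+iy$ and $\alpha=\xi z-t\operatorname{Re}\lambda$. Then
\[
e^{i\omega t}u=\zeta^m\sqrt{g(|\zeta|^2)}+e^{\sigma t}\big(Ve^{2im\theta}e^{i\alpha}-\overline We^{-i\alpha}\big)+\mathcal O_{C^1}(e^{2\sigma t}).
\]
The functions $Ve^{2im\theta}$ and $W$ are of class $C^1$, and the first vanishes at the origin. Since $g$ is bounded below on $[0,r_0^2]$, every zero with $|\zeta|\le r_0$ satisfies $|\zeta|\le Ce^{\sigma t/m}$.

In the variable $\tilde\zeta=e^{-\sigma t/m}\zeta$ we have, as $t\to-\infty$,
\[
e^{-\sigma t}e^{i\omega t}u=\sqrt{g(0)}\,\tilde\zeta^{\,m}-\overline{W(0)}\,e^{-i\alpha}+o(1).
\]
The error tends to zero in $C^1$ on bounded sets of $\tilde\zeta$, uniformly in $z$. Because $W(0)\neq0$, the polynomial on the right has $m$ simple roots. By the inverse function theorem, for sufficiently negative $t$ each cross-section of $u(t)$ has exactly $m$ zeros in $\{r\le r_0\}$. All have positive Jacobian, hence charge one. Their distance from the axis is asymptotic to
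\[
\big(|W(0)|/\sqrt{g(0)}\big)^{1/m}e^{\sigma t/m}.
\]

By \eqref{helical}, the zero set is invariant under the rotation by $2\pi/m$ and under the screw motions that preserve $m\theta+\xi z$. The zeros in each cross-section therefore form a regular $m$-gon, whose vertices trace the $m$ helices in the statement.

Finally, fix a time $t_1$ at which this description holds. Then $u(t_1)$ does not vanish on the axis, so it lies at a positive distance from the compact orbit $\{e^{i\varphi}U:\varphi\in\R\}$. It is reached from the initial data $u(t)$, $t<t_1$, whose distance from the orbit tends to zero as $t\to-\infty$. This proves orbital instability and completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
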